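\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{GS}{Theorem GS}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Products of many integers avoiding perfect powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_k(N)$ be the largest size of a subset of $\{1,\dots,N\}$ in which no $k$ distinct elements multiply to a square. We prove that $F_k(N)=(0.828499\ldots+o(1))N$ for every sufficiently large odd $k$. This proves Tao's conjecture on the limit as $k\to\infty$, and his bolder conjecture for all but finitely many $k$. The result is exact: for $N\ge5k$, every extremal set is the set on which a completely multiplicative function equals $-1$. The same asymptotic formula, with the same constant, holds for $d$-th powers whenever $k$ is large in terms of $d$ and $d\nmid k$.
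\end{abstract}

\maketitle

\section{Introduction}

Write $[X]$ for the set of positive integers up to $X$. Let $F_{k,d}(N)$ be the largest size of a set $A\subseteq[N]$ in which no product of $k$ distinct elements is a $d$-th power, and put $F_k=F_{k,2}$. For $d\nmid k$, define $f_{k,d}(N)\le F_{k,d}(N)$ in the same way with repetitions allowed.

\subsection*{Previous results}
Erd\H os, S\'ark\"ozy and S\'os \cite{ESS} found the asymptotics of $F_k(N)$ for even $k$ and showed that $F_3(N)\sim N$. Verstra\"ete \cite{V} showed that $F_{k,d}(N)\ll N/\log N$ when $d\mid k$ and $k\ge d^2$. Fleiner, Juh\'asz, K\"ov\'er, Pach and S\'andor \cite{FJKPS} studied cubes, and Yang and Zhao \cite{YZ} found the asymptotics of $N-F_{2,d}(N)$ for $d\ge 3$. To our knowledge, no asymptotic formula was known for any pair with $d\nmid k$ and $k\ge d+2$. In particular none was known for squares and any odd $k\ge5$.

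Put
\[
\alpha=\frac1{1+\sqrt e}=0.3775\ldots,\qquad
c=1-\log(1+\sqrt e)+2\int_1^{\sqrt e}\frac{\log t}{t+1}\,dt=0.171500\ldots.
\]
The number $c$ is the Hall--Montgomery constant. Granville and Soundararajan \cite[Corollary 1]{GS} proved the following.

\begin{GS}
Let $f=f_N$ be completely multiplicative with values in $[-1,1]$. Then $\frac12\sum_{n\le N}(1-f(n))\le(1-c+o(1))N$. Equality holds if and only if
\[
\sum_{p\le N^\alpha}\frac{1-f(p)}p+\sum_{N^\alpha<p\le N}\frac{1+f(p)}p=o(1).
\]
\end{GS}

Since $\alpha>1/3$, it follows that $(1-c+o(1))N$ integers $n\le N$ have exactly one prime factor above $N^\alpha$, counted with multiplicity. Hence $f_{k,d}(N)\ge(1-c+o(1))N$ whenever $d\nmid k$, as noted in \cite{FJKPS}. It also follows that $F(N)=(1-c+o(1))N$, where $F(N)$ is the largest size of a subset of $[N]$ in which \emph{no} odd number of elements multiply to a square; see \cite{Tao}.

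For fixed $k$ the best upper bound is due to Tao \cite{Tao}. Answering a question of Erd\H os, he proved that $F_k(N)\le(1-c_k+o(1))N$ for $k\ge4$, with a constant $c_k>0$ much smaller than $c$. He sketched the same for $F_{k,d}$ when $k\ge d+2$. He conjectured that the limiting value of $F_k(N)/N$ tends to $1-c$ as $k\to\infty$ through odd values, and, more boldly, that it equals $1-c$ for every odd $k\ge5$.

\subsection*{New results}

\begin{theorem}\label{t:sq}
There is an absolute constant $k_0$ such that
\[
F_k(N)=F(N)\qquad\text{for all odd }k\ge k_0\text{ and all }N\ge5k.
\]
In this range every extremal set has the form $\{n\le N:f(n)=-1\}$ with $f$ completely multiplicative and $\pm1$-valued. In particular $F_k(N)=(1-c+o(1))N$ for each odd $k\ge k_0$.
\end{theorem}

From now on $d\ge2$ is fixed, and implied constants may depend on $d$. An \emph{additive function} means a completely additive function $g:\mathbb N\to\Z/d\Z$. For $a\in\Z/d\Z$ put
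\[
M_a(N)=\max_g\#\{n\le N:g(n)=a\}.
\]

\begin{theorem}\label{t:d}
There is $k_0(d)$ such that, for every fixed $k\ge k_0(d)$ with $d\nmid k$,
\[
F_{k,d}(N)\sim f_{k,d}(N)\sim(1-c)N.
\]
Moreover $f_{k,d}(N)=\max_{a:\,ka\ne0}M_a(N)$ for all large $N$.
\end{theorem}

The proofs use compactness and give no value for $k_0$. Tao's bolder conjecture remains open for odd $k$ with $5\le k<k_0$.

Both theorems follow from the next two. The first extends Theorem GS to every modulus.

\begin{theorem}\label{t:level}
Let $a\neq0$. Then $M_a(N)=(1-c+o(1))N$. If $g=g_N$ takes the value $a$ on $(1-c+o(1))N$ integers in $[N]$, then
\begin{equation}\label{e:stab}
\sum_{p\le N^\alpha,\ g(p)\ne0}\frac1p+\sum_{N^\alpha<p\le N,\ g(p)\ne a}\frac1p=o(1).
\end{equation}
\end{theorem}

Let $G$ be the multiplicative group of positive rationals modulo $d$-th powers. A \emph{relation of length $r$} in $A$ is an identity $n_1^{e_1}\cdots n_r^{e_r}=1$ in $G$, with $n_i\in A$ and $e_i=\pm1$; repetitions are allowed. Call $A$ \emph{$(a,L)$-consistent} if $(e_1+\dots+e_r)a=0$ for every relation of length at most $L$. A level set $\{g=a\}$ is $(a,L)$-consistent for every $L$. The central result of the paper is a converse with $L$ bounded.

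\begin{theorem}\label{t:rigid}
There is $L=L(d)$ with the following property. If $a\ne0$, $N\ge L$, and $A\subseteq[N]$ is $(a,L)$-consistent with $|A|\ge M_a(N)$, then $A=\{n\le N:g(n)=a\}$ for some additive function $g$.
\end{theorem}

For $d=2$, Theorem \ref{t:level} is Theorem GS applied to $f=(-1)^g$. So the proof of Theorem \ref{t:sq} needs only Sections \ref{s:ded} and \ref{s:rigid}.

\subsection*{Method}
Theorem \ref{t:rigid} is a linearity test in the spirit of Blum, Luby and Rubinfeld \cite{BLR}. The difficulty is that a typical integer has about $\log\log N$ prime factors, while only relations of bounded length are available. We measure elements of $G$ by word length with respect to $A$ and a few extra generators, and we reveal the prime factors of a random integer in increasing order. A stopping-time argument keeps all partial products short, and this places almost all of $A$ in a level set. We then show that the elements of $A$ outside the level set are outnumbered by the elements that $A$ is forced to omit. That step adapts the proofs of the maximal inequalities of Ottaviani and Hoffmann-J\o rgensen (see \cite[Chapter 6]{LT}). Splitting a random integer into independent factors is also a key device in \cite{Tao}.

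\section{Deduction of Theorems \ref{t:sq} and \ref{t:d}}\label{s:ded}

\begin{proof}[Proof of Theorem \ref{t:sq}]
Take $d=2$ and $k_0\ge L(2)$ large. Clearly $M_1(N)\le F(N)\le F_k(N)$. Let $A$ be extremal for $F_k(N)$, so that $|A|\ge M_1(N)\ge0.82N$.

Suppose $A$ is not $(1,L)$-consistent. After cancelling repeated elements in pairs, we get an odd number, at most $L$, of distinct elements with square product. There are fewer than $0.61N$ squarefree numbers in $[N]$. So after removing at most $k\le N/5$ elements from $A$, we can still find two whose product is a square. Adding such pairs one at a time gives $k$ distinct elements with square product, a contradiction. (This padding is S\'andor's; see \cite{Tao}.)

By Theorem \ref{t:rigid}, $A$ is a level set $\{g=1\}$, and $|A|=M_1(N)$.
\end{proof}

A \emph{$t$-grid} is a set of $t^2$ distinct integers $x_iy_j$, $1\le i,j\le t$. The following lemma is standard in this subject (compare \cite{ESS,V}).

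\begin{lemma}\label{l:grid}
Fix $t$ and $\delta>0$. For large $N$, every $A\subseteq[N]$ with $|A|\ge\delta N$ contains a $t$-grid.
\end{lemma}

\begin{proof}
We have $\sum_{n\in A}\sum_{p\mid n}\log p\ge(\delta-o(1))N\log N$. Primes outside $[N^{\delta/4},N^{1-\delta/4}]$ contribute at most $(\delta/2+o(1))N\log N$. So for some $Q$ in this range, a positive proportion of the pairs $(p,m)$ with $Q\le p<2Q$ and $m\le N/Q$ have $pm\in A$. Discard the $o(N/Q)$ values of $m$ with a prime factor in $[Q,2Q)$. The remaining products are distinct, and a large bipartite graph of positive density contains $K_{t,t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:d}]
Take $k_0(d)=d^4L+d^3$. For a nonempty set $A$, let $\Sigma(A)$ be the subgroup of $\Z/d\Z$ generated by the sums $\sum e_i$ of its relations of length at most $L$. We use two observations.

(i) If $k\notin\Sigma(A)$, some $a$ annihilates $\Sigma(A)$ and has $ka\ne0$. Then $A$ is $(a,L)$-consistent, so $|A|\le M_a(N)$ by Theorem \ref{t:rigid}.

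(ii) Every element of $\Sigma(A)$ is a sum of at most $d$ generators. Replacing each $n^{-1}$ by $n^{d-1}$, we see that it is the residue of the length $r\le d^2L$ of some relation $n_1\cdots n_r=1$.

If $A$ is admissible for $f_{k,d}$, then $k\notin\Sigma(A)$, since a relation from (ii) can be padded with blocks of $d$ equal elements. Conversely, a level set $\{g=a\}$ with $ka\ne0$ is admissible. With (i), this proves the exact formula. Theorem \ref{t:level} gives the asymptotics of $f_{k,d}$.

Now let $A$ be extremal for $F_{k,d}(N)$. Let $A'$ be the union of the $t$-grids in $A$, where $t=(k+1)d$. By Lemma \ref{l:grid}, $|A\setminus A'|=o(N)$. By (i) and Theorem \ref{t:level}, it suffices to show that $k\notin\Sigma(A')$.

Otherwise (ii) gives a relation $n_1\cdots n_r=1$ in $A'$ with $r\equiv-k\pmod d$ and $r\le d^2L$. Each $n_i$ lies in $k+1$ $d$-grids in $A$ that meet only at $n_i$. The product of a $d$-grid is a $d$-th power, so its other $d^2-1$ elements multiply to $n_i^{-1}$ in $G$. Choosing greedily, we get $r(d^2-1)$ distinct elements of $A$ whose product is a $d$-th power.

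The number $k-r(d^2-1)$ is a multiple of $d$ and is at least $d^3$. It is therefore a sum of terms $d^2$ and $d^2+d$. By Lemma \ref{l:grid}, we can pad with new $d$-grids and new $(d+1)$-grids minus their diagonals. This gives $k$ distinct elements whose product is a $d$-th power, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:rigid}}\label{s:rigid}

In this section we assume Theorem \ref{t:level}.

\subsection{The product measure}
For a set $I$ of primes up to $N$, let $\nu_I$ be the law of $\prod_{p\in I}p^{v_p}$, where the $v_p$ are independent and $\mathbb P(v_p=j)=(1-1/p)p^{-j}$. Thus $\nu_I(m)=m^{-1}\prod_{p\in I}(1-1/p)$ if all prime factors of $m$ lie in $I$. When $I$ consists of all primes up to $N$ we write $\nu$. By Mertens' theorem, $\nu(m)\asymp1/(m\log N)$ for $m\le N$.

We also regard these as measures on $G$. A geometric variable is a sum of $d$ independent, identically distributed negative binomial variables. So each $\nu_I$ is a $d$-fold convolution power.

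We write $m_{\le z}$, $m_{>z}$ and $m_{(y,z]}$ for the parts of $m$ composed of the primes in the indicated ranges.

For $E\subseteq[X]$, let $E^\downarrow$ consist of $E$ and all quotients $n/q$, where $n\in E$ and $q$ is a prime power dividing $n$. Summing $\log X=\log(X/n)+\sum_{q\mid n}\Lambda(q)$ over $n\in E$ and using Chebyshev's bound gives
\begin{equation}\label{e:down}
|E|\ll\frac X{\log X}\sum_{m\in E^\downarrow}\frac1m\qquad(X\ge2).
\end{equation}

We also use Tur\'an's variance bound in the following form. If a set of primes up to $\sqrt N$ has reciprocal sum $\ell$, then all but $O(N/\ell)$ integers in $[N]$ have at least two prime factors in it.

\begin{lemma}\label{l:atom}
Let $\delta>0$, let $N$ be large, and let $A\subseteq[N]$ with $|A|\ge\delta N$. Let $B\subseteq G$ be the set of products of $2d$ elements of $A\cup A^{-1}$. Then $\nu(xB)\gg_\delta1$ for some $x\in G$.
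\end{lemma}

\begin{proof}
Constants here may depend on $\delta$. Put $R=\lfloor\log_2N\rfloor$. For $u\in[R]$ choose primes $x_u,y_u\in[2^u,2^{u+1})$ and an integer $z_u\in[N/2^u]$, uniformly and independently. Let
\[
E=\{(u,v):u+v\le R,\ x_uy_vz_{u+v}\in A\}.
\]
By Tur\'an's bound, there is $\eta\gg1$ such that $\gg N$ elements of $A$ have the form $pqm$ with primes $p,q>N^\eta$. For such an element, put $u=\lfloor\log_2p\rfloor$ and $v=\lfloor\log_2q\rfloor$. Then $(x_u,y_v,z_{u+v})=(p,q,m)$ with probability $\gg uv/N\gg R^2/N$. Hence $\mathbb E|E|\gg R^2$, and $|E|\gg R^2$ with probability $\gg1$.

By the multidimensional Szemer\'edi theorem \cite{FK} and Varnavides' averaging argument \cite{Va}, a subset of $[R]^2$ of positive density contains $\gg R^3$ homothetic copies of any fixed finite pattern. So when $|E|\gg R^2$, there are $\gg R^3$ triples $(u,v,h)$ with $h\ge1$ such that $(u,v+jh)$ and $(u+h,v+jh)$ lie in $E$ for $0\le j<d$. With $s=u+v$ we have, in $G$,
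\[
\frac{z_{s+dh}}{z_s}=\prod_{j=0}^{d-1}\frac{x_{u+h}\,y_{v+jh}\,z_{s+(j+1)h}}{x_u\,y_{v+jh}\,z_{s+jh}}\in B.
\]
So the expected number of pairs $s<s'$ with $z_{s'}/z_s\in B$ is $\gg R^2$. Since $\sum_s\mathbb P(z_s=m)\le4/m$, independence gives
\[
\sum_{m,m'\le N,\ m'/m\in B}\frac1{mm'}\gg(\log N)^2.
\]
Thus $\nu(mB)\gg1$ for some $m$.
\end{proof}

\subsection{Passing to a limit}
Suppose Theorem \ref{t:rigid} is false. Then, for some $a\ne0$ and every $j$, there are $N_j\ge j$ and an $(a,j)$-consistent set $A_j\subseteq[N_j]$ with $|A_j|\ge M_a(N_j)$ that is contained in no level set $\{g=a\}$.

Take an ultraproduct. We get an unlimited integer $N$ and an internal set $A\subseteq[N]$, and $G$ now denotes the ultrapower. It suffices to find an internal additive function equal to $a$ on all of $A$. The words ``null'' and ``almost every'' refer to Loeb measures, and $o(1)$ means infinitesimal. The letters $J,J_i,\eps,\eta$ and all implied constants are standard.

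By consistency, sending every element of $A$ to $a$ defines a homomorphism on the subgroup generated by $A$ (using finite products only). Since $G$ has exponent $d$, this extends to a homomorphism
\[
\phi:G\to\Z/d\Z,
\]
which need not be internal.

Let $H_0$ be generated by $A$ and the standard primes. Let $H_{i+1}$ be generated by $H_i$ and representatives of its countably many cosets that are not $\nu$-null. Put $H=\bigcup H_i$. If $xH$ is non-null, then so is some $xH_i$, and hence $x\in H$. By Lemma \ref{l:atom} some coset is non-null. So \emph{$H$ is the unique $\nu$-non-null coset of $H$.}

The group $H$ is generated by $A$ and a sequence $t_1,t_2,\ldots$. Let $B_J$ be the set of products of at most $J$ elements of $A\cup\{t_1,\dots,t_J\}$ and their inverses. Put
\[
\|x\|=\min\{J:x\in B_J\},
\]
with $\|x\|=\infty$ for $x\notin H$. This length is symmetric and subadditive, and it is at most $1$ on $A$.

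Each $B_J$ is internal. So is the restriction of $\phi$ to $B_J$, since it is specified by the finitely many values $a,\phi(t_1),\dots,\phi(t_J)$. Countable saturation has two consequences. First, every internal subset of $H$ lies in some $B_J$. Second, there is an internal additive function $g$ with
\begin{equation}\label{e:g}
g(p)=\phi(p)\quad\text{for all primes }p\in H.
\end{equation}

\begin{lemma}\label{l:chain}
If all prime factors of $m$ and all partial products $m_{\le z}$ lie in $H$, then $g(m)=\phi(m)$.
\end{lemma}

\begin{proof}
The partial products lie in a single $B_J$. So $z\mapsto\phi(m_{\le z})$ and $z\mapsto g(m_{\le z})$ are both internal. They have the same increments by \eqref{e:g}, and internal induction applies.
\end{proof}

\subsection{Almost all of $A$ lies in a level set}

\begin{lemma}\label{l:coset}
For every internal set $I$ of primes up to $N$, the unique $\nu_I$-non-null coset of $H$ is $H$.
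\end{lemma}

\begin{proof}
Suppose $\nu=\rho*\rho'$ with internal probability measures $\rho,\rho'$. By averaging, $\rho(xB_J)\ge\nu(B_J)$ for some $x$. So $\rho$ has a non-null coset, and so does $\rho'$. The product of two such cosets is $\nu$-non-null and therefore equals $H$. Hence $\rho$ has exactly one non-null coset.

This applies to $\nu_I$, and also to a measure $\rho$ with $\rho^{*d}=\nu_I$. If $xH$ is non-null for $\rho$, then $x^dH=H$ is non-null for $\nu_I$.
\end{proof}

Call $m$ \emph{regular} if its prime factors lie in $H$ and $g(m)=\phi(m)$.

\begin{lemma}\label{l:reg}
With respect to $\nu$, almost every $m\in H$ is regular.
\end{lemma}

\begin{proof}
Fix $J$ and $\eps>0$, and let $m$ have law $\nu$. Call $x\in G$ \emph{$z$-popular} if $\mathbb P(x\,m_{>z}\in B_J)\ge\eps$. By Lemma \ref{l:coset}, every such $x$ lies in $H$.

Consider the event that $m\in B_J$ and that, for some $z$, the partial product $m_{\le z}$ is not $z$-popular. Conditioning on the least such $z$ and on $m_{\le z}$ shows that this event has probability at most $\eps$.

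Since $J$ and $\eps$ are arbitrary, almost every $m\in H$ has all its partial products in $H$. Then $p^{v_p(m)}\in H$ for every $p$. Almost surely no square of an unlimited prime divides $m$, and the standard primes lie in $H$. So all prime factors of $m$ lie in $H$, and Lemma \ref{l:chain} applies.
\end{proof}

Put $\sigma_J=\sum_{p\le N,\ \|p\|>J}1/p$.

\begin{lemma}\label{l:ae}
The sets $A$ and $\{n\le N:g(n)=a\}$ differ by $o(N)$ elements, and $g$ satisfies \eqref{e:stab}.
\end{lemma}

\begin{proof}
The prime factors of a regular number lie in a single $B_J$. By Lemma \ref{l:reg} there is therefore a $J$ for which the event that $m$ has no prime factor of length above $J$ is non-null. This event has probability at most $e^{-\sigma_J}$, so $\sigma_J$ is limited.

By Tur\'an's bound, almost every $n\in[N]$ can now be written as $pm$ with $\|p\|\le J$ and $p>N^\eta$ for some $\eta>0$. If $n\in A$, then $m\in H$.

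For any internal set $E$,
\[
\#\{pm\le N:p>N^\eta,\ m\in E\}\le\sum_{m\in E,\ m\le N^{1-\eta}}\pi(N/m)\ll\eta^{-1}N\nu(E).
\]
By Lemma \ref{l:reg}, the irregular elements of $H$ can be covered by an internal set $E$ of arbitrarily small standard measure. So for almost every $n\in A$ the cofactor $m$ is regular, and $g(n)=\phi(n)=a$. As $|A|\ge M_a(N)$, both assertions follow from Theorem \ref{t:level}.
\end{proof}

\subsection{Most integers are short}

\begin{lemma}\label{l:tail}
For every $\eps>0$ there is a $J$ such that:
\begin{enumerate}
\item[(a)] $\sigma_J\le\eps$;
\item[(b)] $\nu_I(B_J)\ge1-\eps$ for every internal set $I$ of primes up to $N$;
\item[(c)] $\#\{m\le X:\|m\|>(d+1)J\}\ll\eps X$ for all $1\le X\le N$, with a constant independent of $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise saturation gives an internal set of primes up to $N$, all outside $H$, with reciprocal sum at least $\eps$. Adding $1$ to $g$ on these primes preserves \eqref{e:g}. Lemma \ref{l:ae} applies to every $g$ satisfying \eqref{e:g}, but the two functions cannot both satisfy \eqref{e:stab}.

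(b) We first show that $H$ has full $\nu$-measure. Suppose that $E\subseteq[N^{1/4}]$ is internal, $\nu$-non-null and disjoint from $H$. The products $pm\le N$ with $m\in E$ and $p>N^{2/3}$ form a non-null subset of $[N]$. By \eqref{e:stab}, almost all of them have $g(pm)=a$, so by Lemma \ref{l:ae} almost all lie in $A$. By (a), almost all have $p\in H$. This forces $m\in H$, a contradiction. So almost every $m\le N^{1/4}$ lies in $H$.

Now let $m$ have law $\nu$ and put $z=N^\eta$. The law of $m_{\le z}$ is $O_\eta(\nu)$ pointwise, and $\mathbb P(m_{\le z}>N^{1/4})\ll\eta$ by Markov's inequality for $\log m_{\le z}$. By (a), $m_{>z}$ is almost surely a product of finitely many primes in $H$. So $m\in H$ with probability $1-O(\eta)$, and $\eta$ is arbitrary.

Choose $J_0$ with $\nu(B_{J_0})\ge1-\eps/d$, and write $\nu_I=\rho^{*d}$. By averaging, $\rho(xB_{J_0})\ge1-\eps/d$ for some $x$. Since $x^d=1$, we get $\nu_I(B_{dJ_0})\ge1-\eps$.

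(c) Take $J$ satisfying (a) and (b). We may assume $X\ge2$. At most $\eps X$ integers in $[X]$ have a prime factor of length above $J$. Let $E$ be the set of the other integers counted in (c). Every element of $E^\downarrow$ has length above $J$. Apply \eqref{e:down}, and then (b) with $I$ the set of primes up to $X$.
\end{proof}

\subsection{Removing the error term}
Fix a small $\eps>0$ and take $J$ from Lemma \ref{l:tail}. In this subsection \emph{implied constants depend only on $d$}. Put
\[
J_1=(d+1)J+1,\qquad J_2=dJ_1+1,\qquad J_3=J_2+J.
\]
Let $S$ be the set of primes $p\le N$ with $\|p\|>J_1$, and let $P$ be the set of the other primes up to $N$. Define
\[
\sigma=\sum_{p\in S}\frac1p,\qquad\tau=\nu_P\{m\le N^{1/4}:\|m\|>J_2\}.
\]
Both numbers are at most $\eps$. They may be infinitesimal, and we do not take standard parts. Note that $\nu_P(m)\asymp1/(m\log N)$ on the support of $\nu_P$.

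If $p\in S$ and $pm\in A$, then $\|m\|>(d+1)J$. So Lemma \ref{l:tail}(c) gives
\begin{equation}\label{e:S}
\#\{n\in A:n\text{ has a prime factor in }S\}\ll\eps\sigma N.
\end{equation}
The number of $n\le N$ with exactly one prime factor in $S$, counted with multiplicity, is at least
\[
\sum_{p\in S}\Big(\Big\lfloor\frac Np\Big\rfloor-\frac{\sigma N}p\Big)\ge\Big(\frac12-\sigma\Big)\sigma N.
\]
By \eqref{e:S}, at least $\sigma N/4$ of these lie outside $A$. If we redefine $g$ on $S$ uniformly at random, each of them has $g(n)=a$ with probability $1/d$. Fix an internal choice of $g$ on $S$ for which at least $\sigma N/(4d)$ of them do. We still have $g=\phi$ on $P$, and by \eqref{e:stab},
\begin{equation}\label{e:quarter}
\sum_{p\le N^{1/3},\ g(p)\ne0}\frac1p\le\frac14.
\end{equation}
Put
\[
\mathcal X=\{n\in A:g(n)\ne a\},\qquad\mathcal Y=\{n\in[N]\setminus A:g(n)=a\},
\]
so that $|\mathcal Y|\gg\sigma N$. We shall prove
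\begin{equation}\label{e:final}
(\sigma+\tau)N\ll|\mathcal X|\ll(\eps\sigma+\tau^2)N.
\end{equation}
The right side is at most $\eps(\sigma+\tau)N$. For small $\eps$ this forces $\sigma=\tau=0$ and $\mathcal X=\emptyset$, which proves Theorem \ref{t:rigid}.

\medskip
\noindent\emph{The lower bound in \eqref{e:final}.}
Let $T$ be the sum of $\lfloor N/p\rfloor$ over the primes $p\in(N^{2/3},N]$ with $g(p)\ne a$. For each such $p$, \eqref{e:quarter} shows that at least three quarters of the $m\le N/p$ have $g(m)=0$. Resetting $g(p)=a$ on these primes would therefore enlarge the level set by at least $T/2$. Hence
\[
|A|\ge M_a(N)\ge|A|-|\mathcal X|+|\mathcal Y|+T/2,
\]
that is, $|\mathcal X|\ge|\mathcal Y|+T/2$. In particular $|\mathcal X|\gg\sigma N$.

For each $m$ counted by $\tau$, let $m'$ be its largest divisor with $g(m')=0$. Any $d$ residues modulo $d$ contain a nonempty subfamily with sum zero. So $m/m'$ is a product of at most $d-1$ primes, each in $P$ and each with $g(p)\ne0$. Thus $\|m'\|>J_1+1$. By \eqref{e:quarter}, the distinct numbers $m'$ that arise satisfy $\sum1/m'\gg\sum1/m\gg\tau\log N$.

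It follows that there are $\gg\tau N$ products $pm'\le N$ with $p>N^{2/3}$. At most $\sigma N$ of them have $p\in S$, and at most $T$ have $g(p)\ne a$. The rest have $g(pm')=a$ and $\|pm'\|>1$, so they lie in $\mathcal Y$. Therefore $\tau N\ll\sigma N+T+|\mathcal Y|\ll|\mathcal X|$.

\medskip
\noindent\emph{The upper bound in \eqref{e:final}.}
Let $m$ have law $\nu_P$. Call an integer $x$ \emph{bad} if $x\le N^{1/8}$ and $\|x\|>J_3$. We claim that, for every $y$,
\begin{equation}\label{e:ott}
\mathbb P\big(m_{(y,z]}\text{ is bad for some }z\big)\ll\tau.
\end{equation}
Condition on the least such $z$ and on $m_{(y,z]}$. The cofactor $m/m_{(y,z]}$ then has law $\nu_I$ with $I=P\setminus(y,z]$. We have $\nu_I([N^{1/8}])\ge\nu([N^{1/8}])\gg1$. By Lemma \ref{l:tail}(b), with probability $\gg1$ the cofactor is at most $N^{1/8}$ and has length at most $J$. In that case $m\le N^{1/4}$ and $\|m\|>J_2$. This proves \eqref{e:ott}.

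Now cut $m$ into blocks. Put $y_0=1$. Let $y_{i+1}$ be the least integer $z>y_i$, if there is one, for which $m_{(y_i,z]}$ is bad or exceeds $N^{1/8}$. Call $m_{(y_i,y_{i+1}]}$ a block. The $y_i$ are stopping times. So by \eqref{e:ott}, conditionally on the earlier blocks, each block is bad with probability $O(\tau)$. Hence the probability that two of the first nine blocks are bad is $O(\tau^2)$.

Suppose that this event does not occur and that $m\le N$. At most seven blocks exceed $N^{1/8}$, so there are at most eight blocks. Each block has length at most $J_3+dJ_1$, and each unfinished block has length at most $J_3$. So every $m_{\le z}$ lies in $H$. Since $g$ was not changed on $P$, Lemma \ref{l:chain} gives $g(m)=\phi(m)$.

Let $E$ be the set of elements of $\mathcal X$ with no prime factor in $S$. We have $g\ne\phi$ at every point of $E$. As $g=\phi$ on $P$, the same holds on $E^\downarrow$. Hence $\nu_P(E^\downarrow)\ll\tau^2$, and \eqref{e:down} gives $|E|\ll\tau^2N$. Together with \eqref{e:S}, this proves \eqref{e:final}. \qed

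\section{Proof of Theorem \ref{t:level}}

This section is independent of Sections \ref{s:ded} and \ref{s:rigid}, and all objects are standard. We reduce to Theorem GS. The use of $\log=1*\Lambda$ and of inclusion--exclusion follows \cite{GS}. Put
\[
\ell(g)=\sum_{p\le\sqrt N,\ g(p)\ne0}\frac1p.
\]
We first treat functions that vanish on the small primes, according to the size of $\ell(g)$.

\begin{lemma}\label{l:conc}
Suppose $g(p)=0$ for $p\le w$ and $\ell(g)\ge1/2$. If $w$ is large enough, then $g$ takes no value more than $0.827N$ times on $[N]$.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $w\to\infty$, uniformly in $g$ and $N$. Let $y$ be least with $\sum_{p\le y,\,g(p)\ne0}1/p\ge1/2$. Then $w<y\le\sqrt N$, and this sum is $1/2+o(1)$. Call an integer \emph{smooth} if all its prime factors are at most $y$. The letter $r$ runs over integers with no prime factor at most $y$, including $1$.

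Let $\Delta(X)$ be the number of smooth $m\le X$ minus the size of the largest level set of $g$ among them. Put $D(X)=\sum_r\Delta(X/r)$. Every level set omits at least $D(N)$ elements of $[N]$. The function $\Delta$ jumps by $0$ or $1$ at each smooth number, so $D$ is the counting function of a set of integers. Define
\[
b(t)=\frac{D(y^t)}{y^t},\qquad\xi(t)=tb(t)-\int_0^tb(s)\,ds,\qquad U=\frac{\log N}{\log y}\ge2.
\]
We must show that $b(U)\ge0.173$.

\emph{Step 1: reduction to $t\le5/4$.} For $X\ge1$ put
\[
\mathcal E(X)=\Delta(X)\log X-\sum_{q\text{ smooth}}\Lambda(q)\Delta(X/q).
\]
Summing $\log X\ge\sum_{q\mid m}\Lambda(q)$ over the smooth $m\le X$ outside a largest level set shows that $\mathcal E(X)\ge0$. For $X=y^t$, the identity $\log r=\sum_{q\mid r}\Lambda(q)$ and the prime number theorem with its classical error term give
\begin{equation}\label{e:xi}
\sum_{r\le X}\mathcal E(X/r)=D(X)\log X-\sum_q\Lambda(q)D(X/q)=\xi(t)X\log y+O(X).
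\end{equation}
So $\xi(t)\ge-o(1)$ for all $t$. For $t\le1$ only the term $r=1$ occurs. For $t\ge2$, keep only the terms with $r>X/y$ and apply \eqref{e:xi} to each of them:
\[
\xi(t)\ge\sum_{X/y<r\le X}\frac1r\Big(\xi\Big(\frac{\log(X/r)}{\log y}\Big)-o(1)\Big)-o(1).
\]

Fix $\eta>0$. Buchstab's function lies in $[1/2,1]$. So, uniformly for $x\ge y$, the number of $r\in(x,(1+\eta)x]$ is between $1/2-o(1)$ and $1+o(1)$ times $\eta x/\log y$; see \cite[Chapter III.6]{Te}. For $s\le1$, the value $\xi(s)$ changes by $O(\eta+y^{-s})$ when $y^s$ changes by a factor at most $1+\eta$. Splitting the sum into such intervals and letting $\eta\to0$ slowly, we get
\[
\xi(t)\ge\frac12\int_0^1\xi(s)\,ds-o(1)=\frac12\int_0^1(2s-1)b(s)\,ds-o(1)\qquad(t\ge2).
\]
The derivative of $t^{-1}\int_0^tb$ is $\xi(t)/t^2$, and $\int_2^Ut^{-2}dt+1/U=1/2$. Therefore
\begin{align}
b(U)&=\frac45\int_0^{5/4}b(t)\,dt+\int_{5/4}^U\frac{\xi(t)}{t^2}\,dt+\frac{\xi(U)}U\notag\\
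&\ge\int_0^1(0.55+0.5t)\,b(t)\,dt+0.8\int_1^{5/4}b(t)\,dt-o(1).\label{e:bU}
\end{align}

\emph{Step 2: the range $t\le5/4$.} Let $\lambda$ be the measure with mass $1/p$ at $\log p/\log y$ for each $p\le y$ with $g(p)\ne0$. Its total mass is $1/2+o(1)$. Let $y^tQ_j(t)$ count the smooth $m\le y^t$ with exactly $j$ such prime factors, counted with multiplicity. Then
\[
Q_0(t)\ge1-\lambda([0,t])-(t-1)_+-y^{-t}-o(1),\qquad
Q_1(t)=\int_{u\le t}Q_0(t-u)\,d\lambda(u)\le\tfrac12+o(1).
\]
We have $g(m)=0$ when $j=0$ and $g(m)\ne0$ when $j=1$. Hence
\[
b(t)\ge\min(Q_0(t),Q_1(t))\ge\big(1-2(t-1)_+\big)Q_1(t)-y^{-t}-o(1).
\]

Let $\theta(t)$ equal $0.55+0.5t$ on $[0,1]$, equal $0.8(3-2t)$ on $(1,5/4]$, and vanish for larger $t$. Put $K(u)=\int_u^\infty\theta(t)\,dt$ and $R(u)=\int_1^{5/4}K(u+v)\,dv$. Explicitly,
\[
K(u)=0.95-0.55u-0.25u^2\quad(0\le u\le1),\qquad K(1+s)=0.15-0.8s+0.8s^2\quad(0\le s\le\tfrac14).
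\]
Also $R(u)\le R(0)=1/60$, and $R(u)=0$ for $u\ge1/4$. By \eqref{e:bU}, $b(U)\ge\int\theta Q_1-o(1)$. Insert the formula for $Q_1$ and the bound for $Q_0$, and use the total mass of $\lambda$. This gives
\[
b(U)\ge\iint\big(K(u)+K(v)-K(u+v)-R(u)-R(v)\big)\,d\lambda(u)\,d\lambda(v)-o(1).
\]

\emph{Step 3: the integrand.} If $u+v\le1$, then $K(u)+K(v)-K(u+v)=0.95+uv/2$. If $u+v=1+s$ with $0\le s\le1/4$, then $uv\ge s$ because $u,v\le1$, and
\[
K(u)+K(v)-K(u+v)=0.95+uv/2-0.25s-1.05s^2\ge0.946.
\]
In both cases the integrand exceeds $0.9$. If $u+v>5/4$, then $u,v>1/4$ and the integrand equals $K(u)+K(v)$. So it is always at least $K^*(u)+K^*(v)$, where $K^*(u)=K(\max(u,0.7))\le0.4425$.

The function $K^*$ is nonincreasing, and $\lambda([u,1])\le\log(1/u)+o(1)$ for $u\ge0.7$ by Mertens' theorem. Hence
\[
b(U)+o(1)\ge\int K^*d\lambda\ge\int_{e^{-1/2}}^1K^*(u)\frac{du}u-o(1).
\]
The last integral equals $0.5075\log(10/7)-0.0075=0.1735\ldots$.
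\end{proof}

\begin{lemma}\label{l:comp}
Let $N$ be large and $a\ne0$. Suppose $g(p)=0$ for $p\le w$ and $\ell(g)\le1/2$. Define a completely multiplicative $f$ by $f(p)=-1$ for $p>\sqrt N$ and, for $p\le\sqrt N$, by
\[
f(p)=1\ \text{ if }g(p)=0,\qquad f(p)=-1\ \text{ if }g(p)=a,\qquad f(p)=0\ \text{ otherwise}.
\]
Then $\#\{n\le N:g(n)=a\}\le\frac12\sum_{n\le N}(1-f(n))+O(N/w)$.
\end{lemma}

\begin{proof}
For $X\le\sqrt N$, at least half of the $m\le X$ have $g(m)=0$. So resetting $g(p)=a$ for all $p>\sqrt N$ does not shrink the level set, and we do so.

Let $Z(n)$ and $W(n)$ count the distinct prime factors of $n$ with $f(p)=-1$ and with $f(p)=0$, respectively. Let $\ell_Z$ and $\ell_W$ be the reciprocal sums of these two kinds of primes up to $\sqrt N$, so that $\ell_Z+\ell_W\le1/2$. Only $O(N/w)$ integers in $[N]$ are divisible by the square of such a prime. Apart from them:
\begin{itemize}
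\item if $W\ge1$, then $f(n)=0$, and $g(n)=a$ requires $W\ge2$ or $Z\ge2$;
\item if $W=0$, then $f(n)=(-1)^Z$ and $g(n)=Za$.
\end{itemize}
Below, sums are over all $n\le N$, and we repeatedly use $\lfloor N/(mp)\rfloor\le\lfloor N/m\rfloor/p$.

\emph{The case $W\ge1$.} Put $V=\sum W$. Then $\sum\binom W2\le\ell_WV/2$. An integer $n\le N$ has at most one prime factor above $\sqrt N$, and the primes in $(\sqrt N,N]$ have reciprocal sum less than $0.7$. So
\[
\sum W\binom Z2\le(\ell_Z^2/2+0.7\ell_Z)V\le\ell_ZV.
\]
The number of $n$ with $W\ge2$, or with $W\ge1$ and $Z\ge2$, is therefore at most
\[
(\ell_W/2+\ell_Z)V\le\tfrac12(1-\ell_W/2)V\le\tfrac12\sum\Big(W-\binom W2\Big)\le\tfrac12\#\{n\le N:W\ge1\}.
\]
This is the required bound in this case.

\emph{The case $W=0$.} Let $n_j$ count the integers with $W=0$ and $Z=j$. If $j$ is even and $ja=a$, then $j\ge4$ and $(j-1)a\ne a$. So it suffices to prove $n_j\le n_{j-1}$ for $j\ge4$.

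Put $S_j=\sum\binom Zj\ge n_j$. Among $j$ primes dividing $n$, at least $j-1$ are at most $\sqrt N$, so $(j-1)S_j\le\ell_ZS_{j-1}$. The union bound gives $n_{j-1}\ge S_{j-1}-jS_j-\ell_WS_{j-1}$. Hence
\[
n_{j-1}-n_j\ge\Big(1-\ell_W-\frac{j+1}{j-1}\ell_Z\Big)S_{j-1}\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:level}]
Taking $g(p)=0$ for $p\le N^\alpha$ and $g(p)=a$ otherwise gives $M_a(N)\ge(1-c+o(1))N$. Now let $g=g_N$ have distribution $\mu$ on $[N]$, and suppose $\mu(a)\ge1-c-o(1)$.

\emph{Removing the small primes.} Let $\chi_0$ be a faithful character of $\Z/d\Z$. The mean of $\chi_0\circ g$ on $[N]$ has modulus at least $1/2$. Hall's inequality \cite[Lemma 1$'$]{GS} bounds this mean by
\[
O\Big(\exp\Big(-\eta_d\sum_{p\le N}\frac{1-\operatorname{Re}\chi_0(g(p))}p\Big)\Big),\qquad\eta_d>0.
\]
So $\sum_{p\le N,\,g(p)\ne0}1/p\ll1$.

Fix $w$. Let $g'$ be $g$ with its values at the primes $p\le w$ reset to $0$, and let $\mu'$ be its distribution on $[N]$. Let $\kappa$ be the law of $\sum_{p\le w}v_pg(p)$, where the $v_p$ are independent and $\mathbb P(v_p=j)=(1-1/p)p^{-j}$. We claim that
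\begin{equation}\label{e:conv}
\mu=\kappa*\mu'+o(1).
\end{equation}

For a character $\chi$ write $\chi\circ g'=1*h$. Then $|h(p^j)|\le2$, and $h(p^j)=0$ when $g'(p)=0$. The standard bound for multiplicative functions bounded on prime powers \cite[Theorem 01]{HT} gives
\[
\sum_{n\le x}|h(n)|\ll\frac x{\log x}\sum_{n\le x}\frac{|h(n)|}n\ll\frac x{\log x}\qquad(2\le x\le N).
\]
So the mean of $\chi\circ g'$ on $[x]$ is $\sum_{n\le x}h(n)/n+O(1/\log x)$. For fixed $s$, this changes by $o(1)$ between $x=N/s$ and $x=N$. Also $\chi\circ g=h_0*(\chi\circ g')$, where $h_0=O_w(1)$ is supported on the $w$-smooth numbers and $\sum h_0(s)/s=\sum_x\kappa(x)\chi(x)$. This proves \eqref{e:conv}. It remains true if $w\to\infty$ slowly enough, which we now assume.

We need an observation about probability measures $\rho,\rho'$ on $\Z/d\Z$. If $\rho(0)\ge1/2$ and $(\rho*\rho')(a)>1/2$, then $\rho'(a)\ge(\rho*\rho')(a)$. Indeed, some $a'$ has $\rho'(a')\ge(\rho*\rho')(a)>1/2$. If $a'\ne a$, then $\beta=\rho(a-a')\le1/2$, and
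\[
(\rho*\rho')(a)\le\beta\rho'(a')+(1-\beta)(1-\rho'(a'))\le1/2,
\]
a contradiction. Applying this to \eqref{e:conv}, one prime $p\le w$ at a time, gives
\[
\mu'(a)\ge\mu(a)-o(1)>0.827.
\]

\emph{The upper bound.} Lemma \ref{l:conc} now gives $\ell(g')<1/2$. By Lemma \ref{l:comp} and Theorem GS, $\mu'(a)\le1-c+o(1)$. So $\mu(a)$ and $\mu'(a)$ both equal $1-c+o(1)$. This proves the formula for $M_a(N)$.

\emph{Proof of \eqref{e:stab}.} Equality holds in Theorem GS for the function $f$ that Lemma \ref{l:comp} attaches to $g'$. So the primes in $(w,\sqrt N]$ contribute $o(1)$ to \eqref{e:stab}.

In particular $\ell(g')=\log(1/(2\alpha))+o(1)<0.3$. For $p>\sqrt N$ with $g'(p)\ne a$, resetting $g'(p)=a$ therefore enlarges the level set by at least $0.4\lfloor N/p\rfloor$. The total gain is $o(N)$, so these primes also contribute $o(1)$.

Finally, \eqref{e:conv} gives $1-c\le\kappa(0)(1-c)+(1-\kappa(0))c+o(1)$, so $\kappa(0)=1-o(1)$. Hence
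\[
\prod_{p\le w}\Big|\frac{1-1/p}{1-\chi_0(g(p))/p}\Big|=\Big|\sum_x\kappa(x)\chi_0(x)\Big|=1-o(1).
\]
Each factor with $g(p)\ne0$ is at most $\exp(-\eta_d'/p)$ for some $\eta_d'>0$. So the primes $p\le w$ contribute $o(1)$ as well.
\end{proof}

\end{document}
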